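\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}

\title[Mass concentration and stability of vacuum for hard spheres]
{A level set estimate for the hard sphere gain term and its applications: mass concentration at blow-up and stability of vacuum on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three dimensional Boltzmann equation for hard spheres. First, we prove a blow-up criterion for bounded solutions of arbitrary size which involves only the mass density: if the solution breaks down in finite time, then there are balls of arbitrarily small radius $r$ containing a mass of at least $r^2|\log r|^{-3}$. Up to the logarithm, this is the threshold dictated by scaling. Nothing is assumed about the local energy, the local entropy or the presence of vacuum. Second, we prove the stability of vacuum on the torus, where the gas cannot disperse: within any ball of a weighted $L^p_{x,v}$ space, $p>3$, all bounded data of sufficiently small mass generate unique global solutions, which stay bounded and converge to a Maxwellian. The data need not resemble a Maxwellian or a spatially homogeneous state. Both results come from an estimate for the part of the gain term which is not compensated by the loss term on a level set.
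\end{abstract}

\maketitle

\section{Introduction and Main results}

Let $\Omega$ be $\R^3$ or $\T^3=\R^3/\Z^3$. The subject of this paper is the Cauchy problem
\begin{equation}\label{E:Cauchy}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad f(0,x,v)=f_0(x,v)\geq0,
\end{equation}
in $(0,\infty)\times\Omega\times\R^3$, for the hard sphere model. Thus $Q(f,f)=Q^+(f,f)-\nu(f)f$, where
\[
\begin{split}
Q^+(f,g)(v)&=\int_{\R^3}\int_{S^2}f(v')g(v_*')\,[\omega\cdot(v-v_*)]_+\,d\omega\,dv_*,\\
\nu(f)(v)&=\pi\int_{\R^3}|v-u|f(u)\,du,
\end{split}
\]
with $v'=v-[\omega\cdot(v-v_*)]\omega$ and $v_*'=v_*+[\omega\cdot(v-v_*)]\omega$. We put
\[
\rho=\int f\,dv,\quad \rho_1=\int\lr{v}f\,dv,\quad m=\iint f_0\,dx\,dv,\quad E=\iint\lr{v}^2f_0\,dx\,dv .
\]
Fix $k>10$ and let $\|f\|_{L^\infty_k}=\|\lr{v}^kf\|_{L^\infty}$. We call $f_0\geq0$ \emph{admissible} if $f_0\in L^\infty_k$ and $0<E<\infty$. No restriction of size is involved. An admissible datum has a unique mild solution which is locally bounded in $L^\infty_k$ on a maximal interval $[0,T^*)$, see Proposition~\ref{P:local}.

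Whether $T^*=\infty$ for all admissible data is a central open problem. The renormalized solutions of DiPerna and Lions~\cite{DL89} are global, but they are not known to be bounded, and for unbounded data they can fail to be unique~\cite{OAI26}. Blow-up has recently been obtained for interactions harder than hard spheres, by Bedrossian et al.~\cite{BCG26} for the Landau equation and by Jiang et al.~\cite{JSW26} for the cutoff Boltzmann equation.

Much of the positive theory rests on estimates for the gain term. Lions~\cite{Lio94} discovered its smoothing property, which Mouhot and Villani~\cite{MV04} used to propagate $L^p$ norms in the spatially homogeneous case. Convolution inequalities were proved by Alonso, Carneiro and Gamba~\cite{ACG10}. He, Jiang, Kuo and Liang~\cite{HJKL24} studied estimates of Hardy-Littlewood-Sobolev type without loss of moments, and applied them to data which are small in a weighted $L^3_{x,v}(\R^3\times\R^3)$ space. Their paper is our starting point, although we do not use its theorems. Like the work of Illner and Shinbrot~\cite{IS84} and the recent results in critical spaces~\cite{CSZ23,Nie26}, it needs both smallness and the escape of the gas to infinity. Two questions remain. What has to happen to a large solution before it breaks down? And is there a small data theory for a gas which cannot escape?

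A bound for the gain term alone cannot answer these questions. On the torus, the equation without loss term blows up even for small Maxwellians. We therefore estimate only the excess of the gain over the loss.

Let $D\subset\R^3$ be a half-open dyadic cube of side $\delta_D\in2^{\Z}$. Let $D^\dagger$ be the union of the dyadic cubes of the same side which do not touch $D$, but whose parents touch the parent of $D$. The sets $D\times D^\dagger$ form the Whitney partition of $\{(w,u):w\neq u\}$, and
\begin{equation}\label{E:Whitney}
\delta_D\leq|w-u|\leq7\delta_D\qquad\text{for }(w,u)\in D\times D^\dagger .
\end{equation}
For functions $f\geq0$ and $0\leq g\leq1$ of the velocity, define
\begin{equation}\label{D:Gamma}
\Gamma(f,g)=\sum_D\delta_D^4\Big(\int_{D^\dagger}f\,du\Big)\Big(\frac1{\delta_D^{3}}\int_Dg\,dw\Big)^{5/3}.
\end{equation}

\begin{thm}\label{T:gain}
Let $\ell\geq3$, $f\geq0$ and $\lr{v}f\in L^1(\R^3)$. Put $h=\lr{v}^\ell f$ and
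\[
g_{j,n}=\min\{(2^{-j}h-1)_+,1\}\,\one_{\{\lr{v}\geq2^n\}},\qquad j,n\in\Z .
\]
There are $C>0$ and $J\in\mathbb N$, depending only on $\ell$, such that
\[
\int_{\lr{v}\geq2^n}\big(2^{-j}\lr{v}^\ell Q^+(f,f)-\nu(f)\big)_+dv\leq C\sum_{i\geq j-J}2^{\frac52(i-j)}\,\Gamma(f,g_{i,n-1}).
\]
\end{thm}

If the exponent $5/3$ in~\eqref{D:Gamma} were $1$, then $\Gamma(f,g)$ would be comparable to the loss $\int\nu(f)g\,dv$. So the gain can compete with the loss only on velocity cubes of which a level set fills a definite fraction.

Our first application concerns solutions of arbitrary size. For a function $\sigma(t,x)\geq0$ and an integer $l\geq0$, let
\[
\Lambda_l(\sigma)=\sup_{0\leq t<T^*}\ \sup_{x}\ 4^{l}\int_{|y-x|\leq2^{-l}}\sigma(t,y)\,dy .
\]
We say that $\sigma$ \emph{does not concentrate} if
\begin{equation}\label{E:Dini}
\sum_{l\geq0}(l+1)\Lambda_l(\sigma)<\infty .
\end{equation}
This holds, for instance, if $\sigma\in L^\infty_tL^p_x$ for some $p>3$.

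\begin{thm}\label{T:criterion}
Let $f_0$ be admissible.
\begin{enumerate}[\rm(a)]
\item Let $\Omega=\R^3$ or $\T^3$. If $\rho$ does not concentrate, then $T^*=\infty$. In particular, if $T^*<\infty$, there are $t_n\to T^*$, $x_n\in\Omega$ and $r_n\to0$ such that
\[
\int_{|x-x_n|\leq r_n}\rho(t_n,x)\,dx\geq\frac{r_n^2}{|\log r_n|^3}.
\]
\item Let $\Omega=\T^3$. If $\rho_1$ does not concentrate, then $T^*=\infty$ and
\begin{equation}\label{E:relax}
\sup_{t\geq0}\|f(t)\|_{L^\infty_k}<\infty,\qquad \lim_{t\to\infty}\|f(t)-\cM\|_{L^\infty_{k'}}=0\quad\text{for all }k'<k,
\end{equation}
where $\cM$ is the Maxwellian with the mass, momentum and energy of $f_0$.
\end{enumerate}
\end{thm}

\begin{rem}
The equation is invariant under $f\mapsto ab^3f(at/b,ax,bv)$, and so is the quantity $r^{-2}\int_{B_r}\rho$. This quantity is the ratio of $r$ to the mean free path. Thus part (a) says that, up to a logarithm, a singularity requires opaque clusters of arbitrarily small size. Heating alone cannot produce one. Neither can an implosion with $\rho\leq C|x|^{-a}$ and $a<1$. This includes the isentropic monatomic Euler implosions behind~\cite{BCG26}, for which $a<6-3\sqrt3<1$.
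\end{rem}

\begin{rem}
The closest results are the conditional regularity theorems for the non-cutoff equation, surveyed in~\cite{Mou18}. Imbert and Silvestre~\cite{IS22} assume pointwise upper bounds on the mass, energy and entropy densities, and a lower bound on the mass density. Henderson, Snelson and Tarfulea~\cite{HST20} removed the last two assumptions from the continuation criterion. These arguments use the diffusion created by grazing collisions, which is absent for hard spheres. Other obstructions to blow-up are given in~\cite{GHS26}, and a large data criterion based on kinetic concentration in~\cite{HJKLP26}. To our knowledge, (a) is the first criterion for hard spheres in terms of the mass density alone. Part (b) may be compared with the theorem of Desvillettes and Villani~\cite{DV05}, which gives a rate of convergence under uniform smoothness, moment and positivity assumptions. The hypothesis of (b) is clearly also necessary for~\eqref{E:relax}.
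\end{rem}

Our second application is unconditional. On the torus, global bounded solutions are classically obtained near a Maxwellian~\cite{Uka74}, possibly with large amplitude but small relative entropy~\cite{DHWY17}, and near a spatially homogeneous solution~\cite{AEP87,GMM17}. These results do not cover a neighborhood of $f=0$. However small the datum is, every particle collides infinitely often, and the evolution becomes fully nonlinear after a long time.

\begin{thm}\label{T:torus}
Let $\Omega=\T^3$ and $3<p\leq\infty$. There are $\ell_0>3$ and $\zeta>0$, depending only on $p$, with the following property. For every $A>0$ there is $m_0=m_0(p,A)>0$ such that, if $f_0$ is admissible and
\[
\|\lr{v}^{\ell_0}f_0\|_{L^p_{x,v}}\leq A,\qquad m=\|f_0\|_{L^1_{x,v}}\leq m_0,
\]
then the solution of~\eqref{E:Cauchy} is global, satisfies~\eqref{E:relax}, and
\begin{equation}\label{E:stable}
\sup_{t\geq0}\|\lr{v}^3f(t)\|_{L^3_{x,v}}\leq m^{\zeta}.
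\end{equation}
In particular, this holds for all admissible data in a small ball about $0$ in the weighted $L^p_{x,v}$ space.
\end{thm}

\begin{rem}
The constant $m_0$ is uniform over the ball. No regularity is assumed, and $f_0/m$ may be arbitrarily concentrated in $x$ or in $v$. Taking $p=1+1/a$, we can allow data as large as $\|\lr{v}^{2\ell_0}f_0\|_{L^\infty}\leq m^{-a}$ for any $0<a<1/2$. At $a=1/2$ the datum can already be an opaque cluster.
\end{rem}

\begin{rem}
We do not decide whether mass concentration occurs, and we do not reach the endpoint $p=3$ in Theorem~\ref{T:torus}. Only hard spheres are treated.
\end{rem}

We follow the mass of the truncations $(h-2^j)_+$ in the manner of De Giorgi. See~\cite{AMSY23} for this method in the non-cutoff case. Velocity averaging~\cite{GLPS88} shows that a level set which is sparse in $\Omega\times D$ can fill $D$ only on a small set of $(t,x)$. By a trace inequality, few collisions take place on that set. The constants in this step do not depend on the length of the time interval, and this takes the place of dispersion.

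Theorem~\ref{T:gain} is proved in Section~\ref{S:gain}. In Section~\ref{S:decomp} we estimate $\Gamma$ along a solution. Sections~\ref{S:criterion} and~\ref{S:torus} contain the proofs of Theorems~\ref{T:criterion} and~\ref{T:torus}. The auxiliary results are collected in Section~\ref{S:tools}.

\medskip
\noindent{\bf Notations}\hfil\\
We write $\lr{v}=(1+|v|^2)^{1/2}$, $\nu=\nu(f)$, $\cT=\partial_t+v\cdot\nabla_x$ and $F^\sharp(t,x,v)=F(t,x+tv,v)$. Note that $\nu\leq\pi\lr{v}\rho_1$. Equations and inequalities involving $\cT$ are understood along almost every characteristic. Functions on $\T^3$ are identified with periodic functions on $\R^3$. The space $L^1_s$ has the norm $\|\lr{v}^sf\|_{L^1}$.

\section{Level set estimate for the gain term}\label{S:gain}

Let $\Pi(u,v)$ be the plane through $v$ orthogonal to $u-v$. Carleman's representation~\cite{Car57} reads
\begin{equation}\label{E:Carleman}
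Q^+(f,g)(v)=\int_{\R^3}\frac{f(u)}{|u-v|}\int_{\Pi(u,v)}g(w)\,dw\,du=\iint f(u)g(w)\,d\Sigma_v .
\end{equation}
Here $d\Sigma_v=\boldsymbol\delta\big((u-v)\cdot(w-v)\big)du\,dw$ is symmetric in $u$ and $w$. On its support,
\[
|w-u|^2=|u-v|^2+|w-v|^2,\qquad |u|^2+|w|^2=|v|^2+|u+w-v|^2\geq|v|^2 .
\]
We introduce the weighted Radon transform
\[
\cR_ug(v)=|v-u|\int_{\Pi(u,v)}\frac{g(w)}{|w-u|^{3}}\,dw,\qquad\text{so that }\ \cR_u1=2\pi .
\]

\begin{lem}\label{L:weight}
Let $\ell\geq3$, $u,w\neq v$ and $(u-v)\cdot(w-v)=0$. After exchanging $u$ and $w$ if necessary,
\begin{equation}\label{E:order}
\lr{w}\geq\frac{\lr{v}}2\qquad\text{and}\qquad\lr{v}^\ell\leq C\lr{w}^\ell\,\frac{|v-u|^3}{|w-u|^3}.
\end{equation}
Consequently, for $f\geq0$ and $h=\lr{v}^\ell f$,
\begin{equation}\label{E:weight}
\lr{v}^\ell Q^+(f,f)(v)\leq C_0\int f(u)|v-u|\,\cR_u\big(h\one_{\{\lr{\cdot}\geq\lr{v}/2\}}\big)(v)\,du\leq2C_0\|h\|_{L^\infty}\,\nu(v).
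\end{equation}
\end{lem}

\begin{proof}
We may assume $|w-v|\leq|u-v|$, so that $|w-u|\leq\sqrt2|v-u|$. If $\lr{w}\geq\lr{v}/2$, then~\eqref{E:order} holds.

Otherwise $\lr{v}>2$ and $|w|\leq|v|/2$. Then $|v-w|\geq\lr{v}/3$ and $|u|^2\geq\frac34|v|^2$. Hence $\lr{u}\geq\lr{v}/2$ and $|u-w|\leq2|u|$, and
\[
\frac{\lr{v}^\ell}{\lr{u}^\ell}\leq C\frac{\lr{v}^3}{\lr{u}^3}\leq C\frac{|v-w|^3}{|u-w|^3}.
\]
This is~\eqref{E:order} with $u$ and $w$ exchanged. The estimate~\eqref{E:weight} follows from the symmetry of $\Sigma_v$.
\end{proof}

\begin{lem}\label{L:Radon}
If $0\leq g\leq1$ and $u\in\R^3$, then
\[
\int_{\R^3}|v-u|\,(\cR_ug)^2\,dv\leq C\sum_{D:\,u\in D^\dagger}\delta_D^4\Big(\frac1{\delta_D^3}\int_Dg\Big)^{5/3}.
\]
\end{lem}

\begin{proof}
The cubes in the sum partition $\R^3\setminus\{u\}$, and there are boundedly many of each size. Write $v=u+s\omega$ with $s>0$ and $\omega\in S^2$. Let $R_D(\omega,s)$ be the integral of $g\one_D$ over the plane $\{(w-u)\cdot\omega=s\}$. By~\eqref{E:Whitney},
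\[
\cR_ug(v)\leq\sum_{\delta_D\geq s/7}s\,\delta_D^{-3}R_D(\omega,s).
\]
Since $\sum_{\delta_D\geq s/7}s/\delta_D\leq C$, the Cauchy-Schwarz inequality gives
\[
(\cR_ug)^2\leq C\sum_{\delta_D\geq s/7}s\,\delta_D^{-5}R_D^2 .
\]
We multiply by $s^3$ and integrate. By the Plancherel identity for the Radon transform,
\[
\int|v-u|(\cR_ug)^2dv\leq\sum_D\frac C{\delta_D}\int_{S^2}\int_\R R_D^2\,ds\,d\omega=\sum_D\frac{2\pi C}{\delta_D}\int_D\int_D\frac{g(w)g(w')}{|w-w'|}\,dw\,dw'.
\]
As $0\leq g\leq1$, rearrangement gives $\int_Dg(w')|w-w'|^{-1}dw'\leq C(\int_Dg)^{2/3}$. So the double integral is at most $C(\int_Dg)^{5/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gain}]
Choose $J$ with $4C_0\leq2^J$. On $\{\lr{w}\geq2^{n-1}\}$ we have
\[
h\leq2^{j-J}+\sum_{i\geq j-J}2^ig_{i,n-1}.
\]
Let $\lr{v}\geq2^n$. We use~\eqref{E:weight}, the inequality $(y-\frac\pi2)_+\leq y^2$ and the Cauchy-Schwarz inequality to get
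\[
\begin{split}
\big(2^{-j}\lr{v}^\ell Q^+(f,f)-\nu\big)_+
&\leq\int f(u)|v-u|\Big(C_0\sum_{i\geq j-J}2^{i-j}\cR_ug_{i,n-1}-\frac\pi2\Big)_+du\\
&\leq C\sum_{i\geq j-J}2^{\frac52(i-j)}\int f(u)|v-u|\,(\cR_ug_{i,n-1})^2\,du .
\end{split}
\]
It remains to integrate in $v$ and apply Lemma~\ref{L:Radon}.
\end{proof}

We also need two pointwise bounds. The second is a variant of the estimates of Carleman and Arkeryd~\cite{Ark83}, see also~\cite{GMM17}.

\begin{lem}\label{L:pointwise}
We have
\begin{equation}\label{E:L8}
\|Q^+(f,g)\|_{L^\infty_v}\leq C\|\lr{v}^3f\|_{L^8_v}\|\lr{v}^3g\|_{L^8_v}.
\end{equation}
If $k>10$ and $0\leq f\leq N\lr{v}^{-k}$, then
\begin{equation}\label{E:barrier}
\lr{v}^kQ^+(f,f)\leq N\Big(\frac\nu2+C_k\,\rho_1\Big).
\end{equation}
The latter remains true, with the same constant, if the collision kernel is multiplied by $\min\{1,L/|v-v_*|\}$ in both $Q^+$ and $\nu$, for any $L>0$.
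\end{lem}

\begin{proof}
Apply the Cauchy-Schwarz inequality to~\eqref{E:Carleman} with the weight $\lr{u}^3\lr{w}^{-3}$ and its reciprocal. The integral of $\lr{\cdot}^{-3}$ over any plane is at most $2\pi$. Hence
\[
|Q^+(f,g)(v)|^2\leq C\int\frac{\lr{u}^3f(u)^2}{|u-v|}\,du\int\frac{\lr{w}^3g(w)^2}{|w-v|}\,dw,
\]
and H\"older's inequality gives~\eqref{E:L8}.

For~\eqref{E:barrier}, let $R$ be large. The pairs $(u,w)$ with $\lr{u},\lr{w}\geq\lr{v}/R$ form a symmetric set. By~\eqref{E:order} with $\ell=k$, they contribute at most
\[
CN\int_{\lr{u}\geq\lr{v}/R}f(u)|v-u|\,du\leq CRN\rho_1 .
\]
The other pairs contribute at most twice as much as those with $\lr{u}<\lr{v}/R$. For such $u$, let $d$ be the distance from $\Pi(u,v)$ to the origin. The numbers $\lr{d}$, $\lr{v}$ and $|v-u|$ agree up to factors $1+O(1/R)$, and
\[
\int_{\Pi(u,v)}\lr{w}^{-k}dw=\frac{2\pi}{k-2}\lr{d}^{2-k}.
\]
So these pairs contribute at most $\frac4{k-2}(1+O(1/R))N\nu\leq N\nu/2$, if $R=R(k)$ is large. The last assertion holds because $|v-v_*|=|w-u|\geq|v-u|$ in~\eqref{E:Carleman}.
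\end{proof}

\section{Decomposition of $\Gamma$}\label{S:decomp}

Let $f$ be the solution with an admissible datum. Fix $\ell\in[3,9/2]$ and an interval $I=[t_0,t_1]\subset[0,T^*)$. With $h=\lr{v}^\ell f$, $j\in\Z$ and $n\geq0$, define
\[
e_{j,n}=(2^{-j}h-1)_+\one_{\{\lr{v}\geq2^n\}},\qquad
S_{j,n}=\big(2^{-j}\lr{v}^\ell Q^+(f,f)-\nu\big)_+\one_{\{\lr{v}\geq2^n\}}.
\]
Then $g_{j,n}=\min\{e_{j,n},1\}$, and the chain rule gives
\begin{equation}\label{E:level}
\cT e_{j,n}+\nu e_{j,n}\leq S_{j,n}.
\end{equation}
Put $\mu_{j,n}(t)=\|e_{j,n}(t)\|_{L^1_{x,v}}$, $P_{j,n}=\|S_{j,n}\|_{L^1(I\times\Omega\times\R^3)}$ and $n^-=\max\{n-1,0\}$. By Theorem~\ref{T:gain},
\begin{equation}\label{E:P}
P_{j,n}\leq C\sum_{i\geq j-J}2^{\frac52(i-j)}\int_I\int_\Omega\Gamma(f,g_{i,n^-})\,dx\,dt .
\end{equation}

Let $q\geq3$. For $y\geq0$, the sum $\sum_j2^{qj}(2^{-j}y-1)_+$ is comparable to $y^q$. Moreover $Q^+(f,f)\leq C\|f\|_{L^\infty_k}\lr{v}^{-k}\nu$ by~\eqref{E:weight}. Since $k>10$, it follows that
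\begin{equation}\label{E:finite}
\sup_{t\in I}\ \sup_{n\geq0}\ \sum_j2^{q(j+n)}\big(\mu_{j,n}(t)+P_{j,n}\big)<\infty .
\end{equation}
We use this only to justify absorptions.

Now fix $(j,n)$ and drop these indices from $e$, $g$ and $S$. Let
\[
V_D=\|e(t_0)\|_{L^1(\Omega\times D)}+\|S\|_{L^1(I\times\Omega\times D)},\qquad V=\mu_{j,n}(t_0)+P_{j,n}.
\]
Integrating~\eqref{E:level}, we get
\begin{equation}\label{E:VD}
\|e(t)\|_{L^1(\Omega\times D)}+\|\nu e\|_{L^1([t_0,t]\times\Omega\times D)}\leq V_D,\qquad t\in I.
\end{equation}
By Fubini's theorem, any numbers $\theta_D\geq0$ satisfy
\begin{equation}\label{E:sumD}
\sum_D\theta_DV_D\leq V\,\sup_v\sum_{D\ni v}\theta_D .
\end{equation}

The decomposition depends on four parameters: $\eta\in(0,1]$, $\alpha\in(0,\frac1{12}]$, $\delta_1\in(0,\frac1{20}]$ and an integer $l_0\geq0$. With a small absolute constant $c_0$, set
\[
l_D=l_0+\lfloor\alpha|\log_2\delta_D|\rfloor,\qquad\kappa_D=c_0\eta\,8^{-l_D},\qquad\kappa_0=c_0\eta\,8^{-l_0}.
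\]
Thus
\begin{equation}\label{E:kappa}
\kappa_0\min\{\delta_D,\delta_D^{-1}\}^{3\alpha}\leq\kappa_D\leq1 .
\end{equation}
The set of times at which $D$ is \emph{filled} is
\[
F_D=\{t\in I:\ \|g(t)\|_{L^1(\Omega\times D)}>\kappa_D\delta_D^3\}.
\]
By~\eqref{E:VD},
\begin{equation}\label{E:filled}
F_D\neq\emptyset\quad\Longrightarrow\quad V_D\geq\kappa_D\delta_D^3 .
\end{equation}
Let $N_D=\sup_D\lr{v}$ and $m_D=\sup_{t\in I}\|f(t)\|_{L^1(\Omega\times D^\dagger)}$. We call $D$ \emph{small} if $\delta_D\leq\delta_1N_D$, and \emph{large} otherwise. For a small cube, $\lr{v}\geq N_D/2$ on $D\cup D^\dagger$. By conservation of mass and energy,
\begin{equation}\label{E:mD}
m_D\leq4EN_D^{-2}\qquad\text{if $D$ is small.}
\end{equation}

\begin{prop}\label{P:key}
Let $\varsigma=5-\ell-3\alpha$ and $\lambda_1\geq E\kappa_0^{-1}\delta_1^{-3-3\alpha}$. Then
\begin{equation}\label{E:key}
\begin{split}
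\int_I\int_\Omega\Gamma(f,g_{j,n})\,dx\,dt\leq{}&\Theta V+\sum_{D\ {\rm small}}\delta_D^4m_D|F_D|\\
&+Cm|I|\sum_{n'\geq n}2^{4n'}\one_{\{2^{j+\varsigma n'}\leq\lambda_1\}},
\end{split}
\end{equation}
where $C$ is an absolute constant and
\[
\Theta=\eta^{2/3}+C_\alpha\,\eta^{-1/3}\sum_{l\geq l_0}(l+1)\Lambda_l(\rho).
\]
Here the supremum in the definition of $\Lambda_l(\rho)$ may be restricted to $t\in I$.
\end{prop}

\begin{proof}
Let $\sigma_D=\int_{D^\dagger}f\,du\leq\rho$ and $G_D=\delta_D^{-3}\int_Dg\,dv\leq1$. We have to estimate $\sum_D\delta_D^4\iint\sigma_DG_D^{5/3}dx\,dt$. For each $D$ we cover $I\times\Omega$ by three regions.

\smallskip
\noindent{\bf Region I: $G_D\leq\eta$.} For fixed $v$, the sets $D^\dagger$ with $D\ni v$ are disjoint. So~\eqref{E:Whitney} gives $\sum_{D\ni v}\delta_D\sigma_D\leq\nu(v)$. The total contribution of this region is therefore at most
\[
\eta^{2/3}\sum_D\iint\delta_D\sigma_D\int_De\,dv\,dx\,dt\leq\eta^{2/3}\|\nu e\|_{L^1(I\times\Omega\times\R^3)}\leq\eta^{2/3}V .
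\]

\smallskip
\noindent{\bf Region II: $G_D>\eta$ and $t\notin F_D$.} The set $I\setminus F_D$ is closed. We cover it by finitely many intervals $I_i=[s_i,s_i']$, chosen as follows. Let $s_1$ be the first point of $I\setminus F_D$. Given $s_i$, let $s_i'$ be the first time at which $\|S\|_{L^1([s_i,s_i']\times\Omega\times D)}=\kappa_D\delta_D^3$. If there is no such time, put $s_i'=t_1$ and stop. Otherwise let $s_{i+1}$ be the first point of $[s_i',t_1]\setminus F_D$, if there is one.

On $\Omega\times D$ define
\[
\gamma_i=\min\Big\{1,\ g^\sharp(s_i)+\int_{I_i}S^\sharp\,dt\Big\}.
\]
By~\eqref{E:level}, $g^\sharp(t)\leq\gamma_i$ for $t\in I_i$. By construction $\|\gamma_i\|_{L^1}\leq2\kappa_D\delta_D^3$. For $i\geq2$, the mass of $g(s_i)$ on $\Omega\times D$ is at most $\kappa_D\delta_D^3=\|S\|_{L^1(I_{i-1}\times\Omega\times D)}$. For $i=1$ it is at most $V_D$. Hence
\begin{equation}\label{E:gamma}
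\sum_i\|\gamma_i\|_{L^2}^2\leq\sum_i\|\gamma_i\|_{L^1}\leq3V_D .
\end{equation}

Let $H_i(t,x)=\delta_D^{-3}\int_D\gamma_i(x-tv,v)\,dv$. Then $G_D\leq H_i$ on $I_i$, and $\|H_i(t)\|_{L^1}\leq2\kappa_D$. With the mollifier $\varphi_l$ of Lemma~\ref{L:trace},
\[
|\varphi_{l_D}*H_i|\leq C8^{l_D}\kappa_D\leq\eta/2
\]
if $c_0$ is small. So, at the points of $I_i\times\Omega$ where $G_D>\eta$,
\[
G_D^{5/3}\leq\eta^{-1/3}G_D^2\leq4\eta^{-1/3}|H_i-\varphi_{l_D}*H_i|^2 .
\]
Lemma~\ref{L:average} gives $\delta_D^4\int_\R\|H_i\|_{\dot H^{1/2}}^2dt\leq C\|\gamma_i\|_{L^2}^2$. By Lemma~\ref{L:trace} and~\eqref{E:gamma}, the cube $D$ contributes at most
\[
C\eta^{-1/3}\sum_{l\geq l_D}\Lambda_l(\rho)\;V_D .
\]
For each $v$ and $l$, at most $C_\alpha(l+1)$ cubes $D\ni v$ have $l_D\leq l$. By~\eqref{E:sumD}, Regions I and II together contribute at most $\Theta V$.

\smallskip
\noindent{\bf Region III: $t\in F_D$.} The cube $D$ contributes at most $\delta_D^4m_D|F_D|$. For the small cubes, this is the second term of~\eqref{E:key}.

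Let $D$ be large with $F_D\neq\emptyset$. Then $N_D\geq2^n$ and $\delta_1N_D<\delta_D\leq2N_D$. Since $g\leq2^{-j}h$, we get from~\eqref{E:kappa}
\[
\kappa_0(\delta_1/N_D)^{3\alpha}(\delta_1N_D)^3\leq\kappa_D\delta_D^3\leq2^{-j}N_D^{\ell-2}E .
\]
Hence $2^jN_D^\varsigma\leq\lambda_1$. The sum of $\delta_D^4$ over all cubes with $2^{n'}\leq N_D<2^{n'+1}$ is at most $C2^{4n'}$. As $m_D|F_D|\leq m|I|$ and $\varsigma>0$, we obtain the last term of~\eqref{E:key}.
\end{proof}

\section{Boundedness of solutions and proof of Theorem~\ref{T:criterion}}\label{S:criterion}

In this section $\rho$ satisfies~\eqref{E:Dini}. Constants may depend on the solution, but not on time.

\subsection{The $L^q$ estimate}
We apply Section~\ref{S:decomp} with $\ell=9/2$, $n=0$ and $q=96$. Let
\[
Y(t)=\sum_j2^{qj}\mu_{j,0}(t),
\]
which is comparable to $\|\lr{v}^{9/2}f(t)\|_{L^{96}_{x,v}}^{96}$.

\begin{prop}\label{P:Lq}
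For every $\theta>0$ there is $C_\theta$ with the following property. If $I=[t_0,t_1]\subset[0,T^*)$, $|I|\leq1$, and $\nu\geq\nu_0\geq0$ on $I$, then
\[
Y(t_1)\leq\big(e^{-\nu_0|I|}+\theta\big)Y(t_0)+C_\theta .
\]
\end{prop}

\begin{proof}
Take $\alpha=1/12$, so that $\varsigma=1/4$, and let $\varepsilon>0$. By~\eqref{E:Dini} we can choose $\eta$, and then $l_0$, so that $\Theta\leq\varepsilon$.

For a small cube, \eqref{E:kappa}--\eqref{E:mD} and $|F_D|\leq1$ give
\[
\delta_D^4m_D|F_D|\leq\theta_DV_D,\qquad\theta_D=4E\kappa_0^{-1}N_D^{-2}\big(\delta_D^{3/4}+\delta_D^{5/4}\big).
\]
The small cubes containing $v$ have $N_D\geq\lr{v}$ and $\delta_D\leq2\delta_1\lr{v}$. So the sum of their $\theta_D$ is at most $CE\kappa_0^{-1}\delta_1^{3/4}$. We choose $\delta_1$ to make this at most $\varepsilon$, and then fix $\lambda_1$.

The last term of~\eqref{E:key} is at most $Cm(\lambda_12^{-j})^{16}\one_{\{2^j\leq\lambda_1\}}$, which is summable against $2^{96j}$. By~\eqref{E:P}, \eqref{E:sumD} and~\eqref{E:key}, the quantity $P=\sum_j2^{qj}P_{j,0}$ satisfies
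\[
P\leq C\varepsilon\big(Y(t_0)+P\big)+C_\varepsilon,
\]
where $C$ is absolute. Since $P<\infty$ by~\eqref{E:finite}, we get $P\leq\theta Y(t_0)+C_\theta$ for $\varepsilon$ small. Finally, \eqref{E:level} gives $Y(t_1)\leq e^{-\nu_0|I|}Y(t_0)+P$.
\end{proof}

\subsection{From $L^q$ to $L^\infty$}

\begin{lem}\label{L:infty}
Assume that $Y$ is bounded and $\nu\geq\nu_0\geq0$ on $[t_0,T^*)$, and that $T^*<\infty$ or $\nu_0>0$. Then $\rho_1$ and $Q^+(f,f)$ are bounded on $[t_0,T^*)$.
\end{lem}

\begin{proof}
In this proof let $h=\lr{v}^{17/4}f$. By~\eqref{E:weight}, Young's inequality and $\cR_u1=2\pi$,
\[
\begin{split}
12h^{11}\lr{v}^{17/4}Q^+(f,f)&\leq\nu h^{12}+C\int f(u)|v-u|\cR_u(h^{12})\,du\\
&\leq\nu h^{12}+CQ^+(f,h^{12}).
\end{split}
\]
Note that $\lr{v}^3h^{12}=(\lr{v}^{9/2}f)^{12}$. So~\eqref{E:L8} yields
\[
\cT h^{12}+\nu h^{12}\leq CW(t,x),\qquad W=\|\lr{v}^{9/2}f\|_{L^{96}_v}^{13}\in L^\infty_tL^{96/13}_x .
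\]
We integrate along characteristics and then against $\lr{v}^{-4}dv$. By~\eqref{E:disp},
\[
\int h^{12}(t,x,v)\lr{v}^{-4}dv\leq C+C\int_0^{t-t_0}e^{-\nu_0s}\big(1+s^{-13/32}\big)ds\leq C .
\]
Thus $\lr{v}^{47/12}f$ is bounded in $L^\infty_{t,x}L^{12}_v$. By H\"older's inequality, $\rho_1$ and $\|\lr{v}^3f\|_{L^8_v}$ are bounded. By~\eqref{E:L8}, so is $Q^+(f,f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:criterion}(a)]
Suppose that $\rho$ does not concentrate and $T^*<\infty$. Proposition~\ref{P:Lq} with $\nu_0=0$ shows that $Y$ is bounded on $[0,T^*)$. By Lemma~\ref{L:infty}, so is $\rho_1$. This contradicts Proposition~\ref{P:local}.

Hence, if $T^*<\infty$, the series~\eqref{E:Dini} for $\rho$ diverges. Its terms are finite, so $\Lambda_l(\rho)>(l\log2)^{-3}$ for infinitely many $l$. This gives $t_n$, $x_n$ and $r_n$. We have $t_n\to T^*$ because $\rho$ is bounded on compact subintervals of $[0,T^*)$.
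\end{proof}

\subsection{Uniform bounds and convergence}
Now $\Omega=\T^3$ and $\rho_1$ does not concentrate. Since $\rho\leq\rho_1$, we know that $T^*=\infty$. The next lemma is in the spirit of the lower bounds of Mouhot~\cite{Mou05}, but needs no pointwise control of the moments.

\begin{lem}\label{L:lower}
There are $t_0$ and $\nu_0>0$ such that $\nu\geq\nu_0\lr{v}$ for $t\geq t_0$.
\end{lem}

\begin{proof}
Otherwise the essential infimum of $\nu(t_n)/\lr{v}$ tends to $0$ along some $t_n\to\infty$. By Theorem~\ref{T:Lions}, we may assume that $f(t_n-s)$ converges in $L^1((0,1)\times\T^3\times\R^3)$ to a Maxwellian $\cM'(v)>0$. Put
\[
d_n(s,x)=\|f(t_n-s,x,\cdot)-\cM'\|_{L^1_v}^{1/8},
\]
which tends to $0$ in $L^1_{s,x}$. We bound $f$ from below by $\min\{f,\cM'\}$ and use~\eqref{E:L8}. This gives $c>0$ such that
\[
Q^+(f,f)(t_n-s,x,v)\geq c-Cd_n(s,x)\qquad\text{for }|v|\leq1 .
\]
Uniformly in $x$, we have
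\[
\begin{split}
&\int_{|v|\leq1}\int_{1/2}^1d_n(s,x-sv)\,ds\,dv\leq C\|d_n\|_{L^1}\to0,\\
&\int_{|v|\leq1}\int_0^1\nu(t_n-s,x-sv,v)\,ds\,dv\leq C\sum_{l\geq0}\Lambda_l(\rho_1)<\infty .
\end{split}
\]
We apply Chebyshev's inequality to both integrals and use Duhamel's formula on $[t_n-1,t_n]$. For $n$ large and almost every $x$, we find $f(t_n,x,\cdot)\geq c'$ on a subset of the unit ball of measure at least $1$. The constant $c'>0$ does not depend on $n$ or $x$. Hence $\nu(t_n)\geq c''\lr{v}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:criterion}(b)]
Apply Proposition~\ref{P:Lq} with $\theta=(1-e^{-\nu_0})/2$ on successive unit intervals after $t_0$. It shows that $Y$ is bounded. By Lemma~\ref{L:infty}, $\rho_1$ and $Q^+(f,f)$ are bounded. Since $\nu\geq\nu_0$, so is $f$.

Let $N=\sup_{t_0\leq t\leq T}\|f(t)\|_{L^\infty_k}$. By~\eqref{E:barrier} and Lemma~\ref{L:lower}, there is $R$ independent of $T$ such that
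\[
(\cT+\nu)(\lr{v}^kf)\leq\tfrac34N\nu\qquad\text{for }\lr{v}\geq R .
\]
Hence $N\leq\|f(t_0)\|_{L^\infty_k}+CR^k+\frac34N$. This is the uniform bound in~\eqref{E:relax}.

It follows that every limit in Theorem~\ref{T:Lions} has the mass, momentum and energy of $f_0$, and so equals $\cM$. Let $d(t,x)=\|\lr{v}^4(f-\cM)\|_{L^8_v}$. The uniform bound gives
\[
d^8\leq C\int|f-\cM|\lr{v}^{-4}dv .
\]
So $d$ is bounded and $\int_t^{t+1}\|d(s)\|_{L^1_x}ds\to0$. Next,
\[
(\cT+\nu)(f-\cM)=Q^+(f,f)-Q^+(\cM,\cM)-\cM\,\nu(f-\cM),
\]
and the right side is bounded in absolute value by $Cd$, by~\eqref{E:L8}. Therefore
\begin{equation}\label{E:conv}
|f-\cM|(t,x,v)\leq Ce^{-\nu_0(t-t_0)}+C\int_0^{t-t_0}e^{-\nu_0s}d(t-s,x-sv)\,ds .
\end{equation}
Integrate this against $\lr{v}^{-4}dv$. The range $s\leq\varepsilon$ contributes $O(\varepsilon)$. By~\eqref{E:disp} with $a=1$, the contribution of $s>\varepsilon$ tends to $0$ as $t\to\infty$, uniformly in $x$. Thus $\|d(t)\|_{L^\infty}\to0$. Now~\eqref{E:conv} gives $\|f(t)-\cM\|_{L^\infty}\to0$, and~\eqref{E:relax} follows by interpolation.
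\end{proof}

\section{Well-posedness on the torus}\label{S:torus}

We now prove Theorem~\ref{T:torus}. Replacing $\ell_0$ by $\ell_0+1$ and using H\"older's inequality, we may assume $3<p\leq4$. Set
\[
\zeta=\frac{p-3}{1000},\qquad\ell_0=\frac4\zeta+3,\qquad r=\frac{p+3}2,\qquad\chi=\frac1{p-1},\qquad\delta_0=m^{(1+\chi+\zeta)/3}.
\]
Constants $C$ depend only on $p$ and $A$, and $m$ is always taken small enough in terms of $p$ and $A$. By H\"older's inequality,
\begin{equation}\label{E:energy}
E\leq m^{1-\zeta/2}\|\lr{v}^{4/\zeta}f_0\|_{L^1}^{\zeta/2}\leq m^{1-\zeta}.
\end{equation}
We argue by continuity, and assume for some $T<T^*$ that
\begin{equation}\label{E:boot}
\|\lr{v}^3f(t)\|_{L^r_{x,v}}\leq1,\qquad0\leq t\leq T .
\end{equation}
Then $\|\rho(t)\|_{L^r}\leq C$. Interpolating with the conserved mass, we have on $[0,T]$
\begin{equation}\label{E:boot2}
\|\rho(t)\|_{L^3}\leq Cm^{6\zeta},\qquad\Lambda_l(\rho)\leq C\min\{4^lm,\,2^{-l(1-3/r)}\},\qquad m_D\leq C\delta_D^2 .
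\end{equation}
We use the notation of Section~\ref{S:decomp} with $\ell=3$.

\subsection{Damping along most characteristics}
At this stage we have no pointwise lower bound for $\nu$. The entropy provides one on average.

\begin{lem}\label{L:entropy}
For every ball $B\subset\R^3$ of radius $2\delta_0$ and every $t<T^*$,
\[
\int_{\T^3}\int_{\R^3\setminus B}f(t)\,dv\,dx\geq\frac{\zeta m}4 .
\]
\end{lem}

\begin{proof}
Denote the left side by $\beta m$, and let $L=\log(1/m)$. By the entropy inequality and Jensen's inequality,
\[
\frac1m\iint f\log f\leq\frac1m\iint f_0\log f_0\leq\chi\log\frac{A^p}m\leq C+\chi L .
\]
Let $G=m\big(|B|^{-1}\one_B+\lr{v}^{-4}\one_{\R^3\setminus B}\big)$. Since $\int G\,dv\leq Cm$, we have $\iint f\log(f/G)\geq-Cm$. By Jensen's inequality and~\eqref{E:energy},
\[
\frac1m\iint_{v\notin B}f\log\lr{v}^2\leq\beta\log\frac E{\beta m}\leq1+\beta\zeta L .
\]
Therefore
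\[
\frac1m\iint f\log f\geq-C-L+(1-\beta)(1+\chi+\zeta)L-2\beta\zeta L\geq-C+(\chi+\zeta-2\beta)L .
\]
Comparing the two bounds gives $2\beta\geq\zeta-C/L$.
\end{proof}

\begin{lem}\label{L:damping}
Assume~\eqref{E:boot}. Let $(e,g,S)=(e_{j,n},g_{j,n},S_{j,n})$, let $D$ be a dyadic cube, and let $0<\tau\leq t\leq T$. With $U=[t-\tau,t]\times\T^3\times D$,
\begin{equation}\label{E:damping}
\|g(t)\|_{L^1(\T^3\times D)}\leq\frac{C}{m\delta_0\tau}\|\nu e\|_{L^1(U)}+\|S\|_{L^1(U)}+\frac{Cm^{6\zeta}\,\delta_D^3}{m\tau\min\{\delta_D,\delta_0\}} .
\end{equation}
\end{lem}

\begin{proof}
If $\delta_D>\delta_0$, we divide $D$ into dyadic cubes of side in $(\delta_0/2,\delta_0]$. So we may assume $\delta_D\leq\delta_0$. Let $B$ be the ball of radius $2\delta_0$ concentric with $D$. For $v\in D$ we have $\nu\geq\delta_0\int_{\R^3\setminus B}f\,du$. By Lemma~\ref{L:entropy}, we can multiply the right side by a function of time with values in $(0,1]$ to get $b(s,x)$ such that
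\[
0\leq b\leq\nu\ \text{ for }v\in D,\qquad b\leq\delta_0\rho,\qquad\int_{\T^3}b\,dx=\bar b:=\frac{\zeta m\delta_0}4 .
\]
By~\eqref{E:boot2},
\[
\|b\|_{L^{3/2}_x}^2\leq\|b\|_{L^1_x}\|b\|_{L^3_x}\leq Cm^{6\zeta-1}\bar b^2 .
\]
Let $X(x,v)=\int_{t-\tau}^tb(s,x+sv)\,ds$. By~\eqref{E:Xray} and Chebyshev's inequality,
\[
\big|\{(x,v)\in\T^3\times D:\ X<\bar b\tau/2\}\big|\leq Cm^{6\zeta-1}\delta_D^2\,\tau^{-1}.
\]
On this set we use $g^\sharp\leq1$. Outside it we use~\eqref{E:level}, which gives
\[
e^\sharp(t)\leq e^\sharp(s)+\int_{t-\tau}^tS^\sharp\,ds'\qquad\text{for all }s\in[t-\tau,t].
\]
We multiply by $b^\sharp(s)/X$ and integrate in $s$, to obtain
\[
g^\sharp(t)\leq\frac2{\bar b\tau}\int_{t-\tau}^t(\nu e)^\sharp ds+\int_{t-\tau}^tS^\sharp ds .
\]
Integration in $(x,v)$ yields~\eqref{E:damping}.
\end{proof}

\subsection{Production on arbitrarily long intervals}
Let $q=11/\zeta$ and $\lambda_1=m^{-\chi-23\zeta}$. For $j\in\Z$ and $n\geq0$, put
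\[
a_{j,n}=2^{-p(j+n)},\qquad b_{j,n}=2^{4n}\big(\lambda_12^{-j-(2-3\zeta)n}\big)^q,\qquad Z=\sup_{0\leq t\leq T}\ \sup_{j,n}\ \frac{\mu_{j,n}(t)}{a_{j,n}} .
\]
The quantity $Z$ is a weak type version of $\sup_t\|\lr{v}^4f\|_{L^p}^p$. It is finite by~\eqref{E:finite}, and $\mu_{j,n}(0)\leq A^pa_{j,n}$.

\begin{prop}\label{P:production}
Assume~\eqref{E:boot}. Let $\theta>0$ be small enough in terms of $p$, and let $m$ be small enough in terms of $p$, $A$ and $\theta$. Then for every interval $I\subset[0,T]$,
\[
P_{j,n}\leq C\big(\theta Za_{j,n}+|I|\,b_{j,n}\big),
\]
where $C$ depends only on $p$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{P:key} with $\alpha=\zeta$, $l_0=0$, $\eta^{2/3}=\theta/4$ and $\delta_1=m^{6\zeta}\delta_0$. Then $\varsigma=2-3\zeta$. Our value of $\lambda_1$ is allowed, because
\[
E\kappa_0^{-1}\delta_1^{-3-3\zeta}\leq C_\theta\, m^{-\chi-22\zeta}.
\]
The last term of~\eqref{E:key} is at most $C|I|b_{j,n}$, as we see from $\one_{\{y\leq\lambda_1\}}\leq(\lambda_1/y)^q$. By~\eqref{E:boot2} and dominated convergence, $\Theta\leq\theta/2$ for $m$ small.

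It remains to treat the small cubes. For such a cube put
\[
\tau_D=\frac{C_1}{m\kappa_D}\Big(\frac1{\delta_0}+\frac{m^{6\zeta}}{\delta_D}\Big).
\]
If $C_1$ is large, then for $\tau=\tau_D$ the first coefficient in~\eqref{E:damping} is at most $1$ and the last term is at most $\kappa_D\delta_D^3/2$. So every $t\in F_D$ with $t\geq t_0+\tau_D$ satisfies
\[
\tfrac12\kappa_D\delta_D^3\leq\|\nu e+S\|_{L^1([t-\tau_D,t]\times\T^3\times D)} .
\]
We integrate in $t$ and use~\eqref{E:VD} and~\eqref{E:filled}. If $F_D\neq\emptyset$, we get
\[
|F_D|\leq\tau_D+\frac{4\tau_DV_D}{\kappa_D\delta_D^3}\leq\frac{5\tau_DV_D}{\kappa_D\delta_D^3}.
\]
Since $\delta_D/\delta_0\leq m^{6\zeta}N_D$, it follows that
\[
\delta_D^4m_D|F_D|\leq\theta_DV_D,\qquad\theta_D=Cm^{6\zeta-1}N_D\,m_D\,\kappa_D^{-2}.
\]
By~\eqref{E:kappa}, \eqref{E:mD} and~\eqref{E:boot2},
\[
m_D\kappa_D^{-2}\leq C_\theta
\begin{cases}
(EN_D^{-2})^{1-4\zeta}\,\delta_D^{2\zeta}&\text{if }\delta_D\leq1,\\
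EN_D^{-2}\,\delta_D^{6\zeta}&\text{if }1\leq\delta_D\leq N_D .
\end{cases}
\]
Hence the sum of $\theta_D$ over the small cubes containing a given point is at most
\[
C_\theta\, m^{6\zeta-1}E^{1-4\zeta}\leq C_\theta\, m^{\zeta}\leq\theta/2 .
\]

Combining~\eqref{E:P}, \eqref{E:sumD} and~\eqref{E:key}, we arrive at
\[
P\leq\mathcal K\big(\theta Za+\theta P+|I|b\big),\qquad(\mathcal Kc)_{j,n}=C\sum_{i\geq j-J}2^{\frac52(i-j)}c_{i,n^-}.
\]
Since $p,q>5/2$, there is $C_2=C_2(p)$ with $\mathcal Ka\leq C_2a$ and $\mathcal Kb\leq C_2b$. Let $\Xi$ be the supremum of $P_{j,n}/(\theta Za_{j,n}+|I|b_{j,n})$. It is finite by~\eqref{E:finite}, and it satisfies $\Xi\leq C_2(1+\theta\Xi)$. So $\Xi\leq2C_2$ when $2C_2\theta\leq1$.
\end{proof}

\subsection{Closing the estimate}

\begin{prop}\label{P:Z}
Under~\eqref{E:boot}, we have $Z\leq Cm^{-73\zeta}$.
\end{prop}

\begin{proof}
Let $\mathcal S_n=\T^3\times\{2^n\leq\lr{v}<2^{n+1}\}$ and $G_{j,n}(t)=\|g_{j,n}(t)\|_{L^1(\mathcal S_n)}$. Then
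\begin{equation}\label{E:resum}
\mu_{j,n}=\sum_{i\geq j}\sum_{n'\geq n}2^{i-j}G_{i,n'},\qquad\text{so that}\qquad Z\leq C\sup_{t,j,n}\frac{G_{j,n}(t)}{a_{j,n}} .
\end{equation}
Put $\lambda_2=m^{-\zeta}\lambda_1\in[1,m^{-1}]$ and $y=2^{j+(2-4\zeta)n}/\lambda_2$.

\smallskip
\noindent{\bf Case 1: $y\leq1$.} Conservation of energy gives $G_{j,n}\leq2^{-j+n+1}E$. Hence
\[
\frac{G_{j,n}}{a_{j,n}}\leq2E\,\lambda_2^{p-1}\,2^{n(3-p+4\zeta(p-1))}\leq2m^{-73\zeta}.
\]
Here we used~\eqref{E:energy}, $\chi(p-1)=1$, $p\leq4$ and $12\zeta\leq p-3$.

\smallskip
\noindent{\bf Case 2: $y>1$.} Let $\tau=m^{-3}2^{3n}(y\lambda_2)^p$. Note that $a_{j,n}\geq(y\lambda_2)^{-p}$ and $b_{j,n}=2^{4n}(m^\zeta2^{-\zeta n}/y)^q$. By the choice of $q$,
\[
\frac{\tau\,b_{j,n}}{a_{j,n}}\leq m^{\zeta q-11}\,2^{(7-\zeta q)n}\,y^{8-q}\leq1 .
\]
So Proposition~\ref{P:production} gives $P_{j,n}\leq C(\theta Z+1)a_{j,n}$ on every interval of length at most $\tau$.

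If $t\leq\tau$, we take $I=[0,t]$ and use $G_{j,n}(t)\leq\mu_{j,n}(0)+P_{j,n}$. If $t>\tau$, we take $I=[t-\tau,t]$ and apply Lemma~\ref{L:damping} to the eight dyadic cubes of side $2^{n+1}$ around the origin. Since $\delta_0\geq m$, we have
\[
\frac{C}{m\delta_0\tau}\leq Cm\leq\theta,\qquad\frac{2^{3n}}{m\delta_0\tau}\leq a_{j,n}.
\]
With~\eqref{E:VD}, this gives $G_{j,n}(t)\leq\theta(Za_{j,n}+P_{j,n})+P_{j,n}+Ca_{j,n}$. In either situation,
\[
G_{j,n}(t)\leq C(\theta Z+1)a_{j,n}.
\]

By~\eqref{E:resum}, $Z\leq C(m^{-73\zeta}+\theta Z)$ with $C$ independent of $\theta$. We now fix $\theta=\theta(p,A)$ so small that the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torus}]
Since $e_{j,n}\geq1$ on $\mathcal S_n\cap\{h\geq2^{j+1}\}$, the definition of $Z$ gives
\[
|\{f(t)>\lambda\}\cap\mathcal S_n|\leq CZ(2^{4n}\lambda)^{-p},\qquad\lambda>0 .
\]
Also $\|f(t)\|_{L^1(\mathcal S_n)}\leq4^{-n}E$. Let $s\in\{3,r\}$ and $\vartheta=\frac{p-s}{p-1}\geq166\zeta$. Interpolating between $L^1$ and weak $L^p$, and using~\eqref{E:energy} and Proposition~\ref{P:Z}, we get
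\[
\|f(t)\|_{L^s(\mathcal S_n)}\leq C\big(E^\vartheta Z^{1-\vartheta}\big)^{1/s}\,2^{-n(4-2\vartheta/s)}\leq Cm^{20\zeta}\,2^{-n(4-2\vartheta/s)} .
\]
We have $4-2\vartheta/s>4-3/s\geq3$. Summing over $n$, with H\"older's inequality in $v$ for $\rho_1$, we obtain
\begin{equation}\label{E:improved}
\|\lr{v}^3f(t)\|_{L^s_{x,v}}+\|\rho_1(t)\|_{L^s_x}\leq Cm^{20\zeta}\leq m^\zeta,\qquad0\leq t\leq T .
\end{equation}

At $t=0$ the same computation applies with $A^p$ in place of $Z$, so~\eqref{E:boot} holds initially with strict inequality. The norm in~\eqref{E:boot} is continuous in $t$, since $f$ is continuous in $L^1$ and locally bounded in $L^\infty_k$. As~\eqref{E:improved} improves~\eqref{E:boot}, both hold on all of $[0,T^*)$.

In particular $\rho_1\in L^\infty_tL^r_x$ with $r>3$, so $\rho_1$ does not concentrate. Theorem~\ref{T:criterion}(b) gives $T^*=\infty$ and~\eqref{E:relax}. The bound~\eqref{E:stable} is~\eqref{E:improved} with $s=3$.
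\end{proof}

\section{Some tools}\label{S:tools}

We begin with an elementary inequality. For $s>0$ and $1\leq a<\infty$,
\begin{equation}\label{E:disp}
\int_{\R^3}|W(x-sv)|\lr{v}^{-4}dv\leq C(1+s^{-3/a})\|W\|_{L^a(\Omega)} .
\end{equation}
For $a=1$ it follows by a change of variables on each unit cube in $v$. The general case follows by H\"older's inequality.

The next lemma is the $L^2$ averaging lemma~\cite{GLPS88} for free transport, with its dependence on the size of the cube.

\begin{lem}\label{L:average}
Let $D$ be a cube of side $\delta$ and $\gamma\in L^2(\Omega\times D)$. Then
\[
\int_\R\Big\|\int_D\gamma(\cdot-tv,v)\,dv\Big\|_{\dot H^{1/2}(\Omega)}^2dt\leq C\delta^2\|\gamma\|_{L^2}^2 .
\]
If $b(s,\cdot)$ has mean $\bar b$ on $\T^3$ for all $s$ in an interval $I$, then
\begin{equation}\label{E:Xray}
\Big\|\int_Ib(s,x+sv)\,ds-\bar b|I|\Big\|_{L^2(\T^3\times D)}^2\leq C\delta^2\int_I\|b(s)\|_{L^{3/2}}^2ds .
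\end{equation}
\end{lem}

\begin{proof}
Take the Fourier transform in $x$, and let $\xi\neq0$. We use Plancherel's theorem in $t$, and the Cauchy-Schwarz inequality on the sections of $D$ orthogonal to $\xi$. These have area at most $C\delta^2$, so
\[
\int_\R\Big|\int_De^{-it\xi\cdot v}\widehat\gamma(\xi,v)\,dv\Big|^2dt\leq\frac{C\delta^2}{|\xi|}\int_D|\widehat\gamma(\xi,v)|^2dv .
\]
This proves the first estimate. The second follows by duality, from the embedding of $\dot H^{1/2}(\T^3)$ into $L^3$ for functions of mean zero.
\end{proof}

The following is a trace inequality in the spirit of Adams~\cite{Ada73}. Let $\varphi$ be a real Schwartz function with $\widehat\varphi=1$ for $|\xi|\leq1$ and $\widehat\varphi=0$ for $|\xi|\geq2$. Put $\varphi_l=8^l\varphi(2^l\cdot)$.

\begin{lem}\label{L:trace}
For $l\geq0$ we have $\|\varphi_l*H\|_{L^\infty}\leq C8^l\|H\|_{L^1(\Omega)}$. If $\sigma\geq0$ has mass at most $4^{-i}\Lambda_i$ in every ball of radius $2^{-i}$, for all $i\geq l$, then
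\[
\int_\Omega\sigma\,|H-\varphi_l*H|^2dx\leq C\Big(\sum_{i\geq l}\Lambda_i\Big)\|H\|_{\dot H^{1/2}}^2 .
\]
\end{lem}

\begin{proof}
The first estimate is immediate. Let $H_i=(\varphi_{i+1}-\varphi_i)*H$. Then $H_i=\varphi_{i+2}*H_i$, so $|H_i|^2\leq C|\varphi_{i+2}|*|H_i|^2$. Covering $\R^3$ by balls of radius $2^{-i}$, we see that $|\varphi_{i+2}(-\cdot)|*\sigma\leq C2^i\Lambda_i$. Hence
\[
\|H_i\|_{L^2(\sigma dx)}\leq C\Lambda_i^{1/2}\,2^{i/2}\|H_i\|_{L^2}.
\]
We sum over $i\geq l$ and use the Cauchy-Schwarz inequality.
\end{proof}

The local theory is standard in nature, and we include a proof in the form we need. The $L^1_2$ estimate in it is the one used for the homogeneous equation, see~\cite{MW99}.

\begin{prop}\label{P:local}
For every admissible $f_0$, the problem~\eqref{E:Cauchy} has a unique maximal non-negative mild solution
\[
f\in L^\infty_{\rm loc}([0,T^*);L^\infty_k)\cap C([0,T^*);L^1_2).
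\]
It conserves mass, momentum and energy. On $\T^3$ it satisfies the entropy inequality, including the dissipation term. If $T^*<\infty$, then $\int_0^{T^*}\|\rho_1(t)\|_{L^\infty}dt=\infty$.
\end{prop}

\begin{proof}
Let $Q_L$ be the operator with the truncated kernel of Lemma~\ref{L:pointwise}. It is bounded and bilinear on $L^\infty_k\cap L^1_2$. So Picard iteration gives a non-negative local solution $f_L$ which satisfies the conservation laws.

Let $N(t)=\sup_{s\leq t}\|f_L(s)\|_{L^\infty_k}$. We integrate~\eqref{E:barrier} along characteristics with the damping factor $e^{-\int\nu}$. The term $N\nu/2$ contributes at most $N(t)/2$, so
\begin{equation}\label{E:Gronwall}
N(t)\leq2N(0)+C\int_0^t\|\rho_1(s)\|_{L^\infty}N(s)\,ds .
\end{equation}
Since $\rho_1\leq CN$, the $f_L$ exist and are uniformly bounded in $L^\infty_k$ on an interval which depends only on $\|f_0\|_{L^\infty_k}$.

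For $f,g\geq0$, the conservation of energy in collisions gives
\[
\int\big(Q_L(f,f)-Q_L(g,g)\big)\,{\rm sgn}(f-g)\lr{v}^2dv\leq C\|f+g\|_{L^1_3(\R^3)}\|f-g\|_{L^1_2(\R^3)},
\]
uniformly in $L\leq\infty$. Moreover,
\[
\|(Q-Q_L)(f,f)\|_{L^1_2(\R^3)}\leq CL^{-1}\|f\|_{L^1_4(\R^3)}\|f\|_{L^1_2(\R^3)}.
\]
By Gronwall's lemma, $f_L$ converges in $C_tL^1_2$ to a solution, and this solution is unique. It also satisfies~\eqref{E:Gronwall}, which gives the continuation criterion.

For the entropy inequality, let $f_\varepsilon=f+\varepsilon\lr{v}^{-k}$. Then $\cT f_\varepsilon=Q(f_\varepsilon,f_\varepsilon)+O(\varepsilon\lr{v}^{1-k})$. We multiply by $\log f_\varepsilon$, integrate, and let $\varepsilon\to0$ using Fatou's lemma.
\end{proof}

Finally we quote the strong convergence theorem for renormalized solutions in a periodic box, due to Arkeryd and Lions. We state it only for the solutions considered here.

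\begin{thm}[Part I, Section V of~\cite{Lio94}]\label{T:Lions}
Let $f$ be a global solution on $\T^3$ as in Proposition~\ref{P:local}, and let $t_n\to\infty$. Along a subsequence, $f(t_n+\cdot)$ converges in $L^1((0,1)\times\T^3\times\R^3)$ to a Maxwellian of mass $m$ which is independent of $t$ and $x$.
\end{thm}

\end{document}
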